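\documentclass{llncs}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Superpolynomial lower bounds for derivations in the Ideal Proof System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\maketitle

\begin{abstract}
  Grochow and Pitassi~\cite{GP18} introduced the Ideal Proof System
  (IPS), in which one arithmetic circuit certifies that a polynomial
  belongs to an ideal. The known superpolynomial lower bounds for these
  certificates restrict the circuit, assume a conjecture, or come from
  a hard input polynomial or from a huge degree.

  We prove a lower bound with none of these features. Over any field,
  we give an explicit $N$-variate polynomial $P$ of degree at most
  $\log N$, with a depth four formula of polynomial size, which belongs
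  to the prime ideal generated by the $2\times2$ minors of several
  generic matrices. Every IPS derivation of $P$ from these minors has
  size $N^{\Omega((\log N)^{1/7})}$. In particular, identities of
  rank-one matrices do not always have short equational proofs.

  Finally, we show that the product of $P$ by a single monomial has a
  derivation of polynomial size, so divisions cannot be eliminated from
  derivations. Our bound is for derivations. The case of refutations
  remains open.
\end{abstract}

\section{Introduction}

Grochow and Pitassi~\cite{GP18} proposed to measure the difficulty of
proving that a polynomial $P$ lies in an ideal $(Q_1,\ldots,Q_\ell)$ by
the size of a circuit which builds $P$ from the $Q_i$. Such a circuit
is an IPS \emph{derivation} of $P$, and it is a \emph{refutation} when
$P=1$. The system is very strong, since it gets all polynomial
identities for free. It simulates Extended Frege, as well as the
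equational proofs of Hrube\v{s} and Tzameret~\cite{HT09,HT15}. The main
problem about it is to find simple statements which need long proofs.

Most progress concerns restricted circuits. Forbes, Shpilka, Tzameret
and Wigderson~\cite{FSTW21} handled multilinear formulas and read-once
oblivious branching programs. Andrews and Forbes~\cite{AF22} handled
constant depth, with a generator which is itself hard for constant
depth. Govindasamy, Hakoniemi and Tzameret~\cite{GHT22}, and then
Hakoniemi, Limaye and Tzameret~\cite{HLT24}, used easy generators, but
had to bound both the depth and the individual degree of the
certificate. For general circuits, Alekseev, Grigoriev, Hirsch and
Tzameret~\cite{AGHT20} obtained a lower bound under a hypothesis of
Shub and Smale.

Very recently, $\mathsf{VP}$ was separated from
$\mathsf{VNP}$~\cite{Cla26,OAI26c}. With the methods of~\cite{FSTW21},
this gives long derivations for general circuits when a hard polynomial
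is put among the data. Long derivations also arise from the ideals of
Mayr and Meyer~\cite{MM82}, whose certificates need doubly exponential
degree. This second phenomenon disappears for homogeneous ideals.
Membership in those is still $\mathsf{PSPACE}$-complete~\cite{May97},
so one does not expect short certificates in general.

None of this says anything about the classical ideals, such as the
ideal which expresses that some generic matrices $X_t$ have rank at
most one. It is prime, and it is generated by the $2\times2$ minors of
the $X_t$. A polynomial belongs to it if and only if it becomes zero
after the substitution $X_t=a_tb_t^{\top}$. Membership is thus one
identity test, and can be decided in randomized polynomial time. Does
every easy member of this ideal have a short derivation? To our
knowledge, not even a conditional answer was known.

In this paper we show that the answer is negative, over every field.
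Our polynomial has degree at most $\log N$ and is the difference of two
products of polynomials of constant degree. Its derivations have size
$N^{\Omega((\log N)^{1/7})}$, with no restriction on their depth, their
degree or their constants. The proof has two new ingredients. First, we
show that any derivation has to pass through a ``half-way'' combination
of the two products. Second, we build the two products on the square of
an expander, so that all these combinations are highly connected
although the two products are not. We conclude by cutting the circuit
at a threshold and applying the Euclidean pricing theorem of
OpenAI~\cite{OAI26a}, which we use as a black box. In
Section~\ref{Sec_upper}, we show that the lower bound collapses as soon
as one may divide by a monomial. We obtain no lower bound for
refutations, and so none for propositional proof systems.

\section{Circuits and derivations}

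We fix an arbitrary field $\F$. Logarithms are in base $2$. In an
arithmetic circuit, the inputs are labeled by variables or by elements
of $\F$, and the other gates are sums and products of fan-in $2$. The
size is the number of gates. We write $[\alpha]$ for the polynomial
computed at a gate $\alpha$.

\begin{definition}[\cite{GP18}]
  Let $P,Q_1,\ldots,Q_\ell\in\F[x]$, and let $z_1,\ldots,z_\ell$ be new
  variables, called placeholders. An IPS derivation of $P$ from
  $Q_1,\ldots,Q_\ell$ is a circuit computing a polynomial $C(x,z)$ such
  that
  \begin{align*}
    C(x,0,\ldots,0)=0\quad\textrm{and}\quad
    C(x,Q_1(x),\ldots,Q_\ell(x))=P(x).
  \end{align*}
\end{definition}

A derivation exists if and only if $P\in(Q_1,\ldots,Q_\ell)$. The
polynomial $C$ does not have to be linear in the placeholders.

We will study $C$ through some tensors of coefficients. For a finite
set $J$, a tensor on $J$ is a function $T:[n]^J\to\F$. Its \emph{rank
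  across} a set $A\subseteq J$ is its rank as a matrix with rows
$[n]^A$ and columns $[n]^{J\setminus A}$.

\begin{definition}
  A system of $M$ wires is a set $J$ of $2M$ ends, partitioned into $M$
  pairs called wires. Its tensor $W$ is defined by $W(\lambda)=1$ if
  the labeling $\lambda\in[n]^J$ gives the same value to the two ends
  of each wire, and $W(\lambda)=0$ otherwise. A set $A\subseteq J$ cuts
  a wire if it contains exactly one of its ends.
\end{definition}

Let $Y_1,\ldots,Y_d$ be disjoint sets of variables and let
$A\subseteq[d]$. A polynomial is \emph{set-multilinear on $A$} if each
of its monomials is a product of one variable of $Y_i$ for each
$i\in A$. For any polynomial $g$, we write $g_A$ for the sum of the
terms of $g$ which have this form.

\section{Lower bounds}

Our main result is the following.

\begin{theorem}\label{Thm_main}
  For every large enough $n$, there are generic matrices $X_t$ in
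  disjoint sets of variables, with $N=n^{4+o(1)}$ variables in total,
  and a homogeneous polynomial $P$ of degree at most $\log N$ such
  that:
  \begin{itemize}
  \item $P$ belongs to the ideal $I$ generated by the $2\times2$ minors
    of the $X_t$,
  \item $P$ is the difference of two products of polynomials of
    constant degree, and this expression can be computed in time
    $N^{O(1)}$,
  \item every IPS derivation of $P$ from these minors has size
    $N^{\Omega((\log N)^{1/7})}$.
  \end{itemize}
\end{theorem}

The theorem applies to the equational proofs of~\cite{HT09,HT15}, once
the minors are added as hypotheses. We can even allow more axioms than
they do. Let us call \emph{equational proof} a sequence of equations
between circuits, each of which is a true polynomial identity, or a
hypothesis $Q_i=0$, or follows from earlier equations by symmetry,
transitivity, addition or multiplication. Its size is the total size of
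its circuits.

\begin{corollary}\label{Cor_eq}
  Every equational proof of $P=0$ from the vanishing of the $2\times2$
  minors of the $X_t$ has size $N^{\Omega((\log N)^{1/7})}$.
\end{corollary}

\begin{proof}
  We build one circuit which contains, for each equation $F=G$ of the
  proof, a derivation of $F-G$. We take $0$ for an identity and $z_i$
  for a hypothesis. Symmetry is a change of sign. Transitivity and
  addition are sums. For multiplication we use
  $F_1F_2-G_1G_2=(F_1-G_1)F_2+G_1(F_2-G_2)$. The size of this circuit
  is linear in the size of the proof. \qed
\end{proof}

Let us now construct $P$. We make no attempt to optimize the constants.
Set $\Delta=2^{24}$ and let $m\geq\Delta^2$ be a power of two. By
Marcus, Spielman and Srivastava~\cite{MSS15}, repeated $2$-lifts of
$K_{\Delta,\Delta}$ give a simple bipartite $\Delta$-regular graph with
$m$ edges whose second largest adjacency eigenvalue is at most
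$2\sqrt\Delta$. We fix such a graph. Its edge set is $E$ and its two
sides are $L$ and $R$. Each side has $p=m/\Delta$ vertices.

\begin{definition}
  A \emph{cell} is a pair $t=(e,f)\in E^2$. It has four \emph{ports}: a
  row port for each endpoint $v$ of $f$, and a column port for each
  endpoint $u$ of $e$. The ports are partitioned into \emph{rings} of
  size $\Delta$ as follows.
  \begin{itemize}
  \item For each edge $e$ and each vertex $v$, the row ring
    $\langle e,v\rangle$ consists of the row ports for $v$ of the cells
    $(e,f)$ with $f\ni v$.
  \item For each vertex $u$ and each edge $f$, the column ring
    $\langle u,f\rangle$ consists of the column ports for $u$ of the
    cells $(e,f)$ with $e\ni u$.
  \end{itemize}
\end{definition}

We join the ports of each ring in a cycle, using $\Delta$ wires. This
gives a system of $M=4m^2$ wires, with set of ends $J$ and tensor $W$.
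Each port holds two ends, which we order arbitrarily. So a labeling
$\lambda\in[n]^J$ is the same thing as a label $\lambda(a)\in[n]^2$ for
each port $a$. We identify a set of ports with the set of ends that it
holds.

Each cell $t$ has its own generic matrix $X_t$ of order $2n^2$. A row
of $X_t$ is a row port of $t$ together with a label, and a column is a
column port of $t$ together with a label. Hence $N=4m^2n^4$. For a row
port $a$ and a column port $b$ of $t$, let $x_{ab}(\lambda)$ be the
entry of $X_t$ in row $(a,\lambda(a))$ and column $(b,\lambda(b))$.

\begin{definition}
  A cell has two \emph{states}. In state $0$, the row port for $v$ is
  paired with the column port for $u$ when $u$ and $v$ are on the same
  side of the graph. In state $1$, they are paired when $u$ and $v$ are
  on opposite sides. We write $\mu_t^i(\lambda)$ for the product of the
  two variables $x_{ab}(\lambda)$ such that $a$ and $b$ are paired in
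  state $i$ of the cell $t$.
\end{definition}

The difference $\mu^0_t(\lambda)-\mu^1_t(\lambda)$ is a $2\times2$
minor of $X_t$. We order the rows and the columns with the side $L$
first, so that it has the usual sign. For a choice of states
$\sigma\in\{0,1\}^{E^2}$, we put
\begin{align*}
  P_\sigma=\sum_{\lambda\in[n]^J}W(\lambda)\prod_{t\in E^2}
  \mu_t^{\sigma_t}(\lambda).
\end{align*}
Our polynomial is $P=P_{\mathbf 0}-P_{\mathbf 1}$, where $\mathbf 0$
and $\mathbf 1$ are the two constant choices. It is homogeneous of
degree $2m^2$.

\begin{proposition}\label{Prop_easy}
  The polynomial $P$ belongs to $I$. Moreover,
  \begin{align*}
    P=\prod_{u,v\textrm{ on the same side}}F_{uv}\ \ -
    \prod_{u,v\textrm{ on opposite sides}}F_{uv},
  \end{align*}
  where the products are over ordered pairs of vertices and each
  $F_{uv}$ is a sum of $n^{2\Delta^2}$ monomials of degree $\Delta^2$.
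\end{proposition}

\begin{proof}
  We have $\mu_t^0(\lambda)\equiv\mu_t^1(\lambda)$ modulo $I$, so all
  the $P_\sigma$ are congruent modulo $I$.

  Given $u$ and $v$, consider the $2\Delta$ rings $\langle e,v\rangle$
  with $e\ni u$ and $\langle u,f\rangle$ with $f\ni v$. Their ports are
  exactly the row port $a$ for $v$ and the column port $b$ for $u$ of
  each of the $\Delta^2$ cells $(e,f)$ with $e\ni u$ and $f\ni v$. Let
  $F_{uv}$ be the sum, over all values of the $2\Delta^2$ wires of
  these rings, of the product of the corresponding variables $x_{ab}$.

  An edge has one endpoint on each side. So each ring occurs for
  exactly one pair $(u,v)$ on the same side, and the pairs of ports
  which occur for these $(u,v)$ are exactly those of state $0$. The sum
  which defines $P_{\mathbf 0}$ therefore factors as the first product.
  In the same way, $P_{\mathbf 1}$ is the second one. \qed
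\end{proof}

\section{Useful propositions}

We start with the Euclidean pricing theorem. A \emph{placed tensor} is
a tensor over $\F$, of any finite format, together with a point of
$\R^D$ for each of its indices. Several indices may have the same
point. The theorem is due to OpenAI~\cite[Theorem~1.1]{OAI26a}. We use
it in the form given by Raz~\cite[Theorem~2]{Raz26}.

\begin{proposition}\label{Prop_price}
  For every field $\F$ and every $D\geq1$, there is a function $H$ from
  placed tensors to $\R_{\geq0}\cup\{-\infty\}$ with the following
  properties.
  \begin{enumerate}
  \item $H(T\otimes T')=H(T)+H(T')$, where all indices keep their
    points.
  \item $H$ does not increase when a linear map is applied jointly to
    all the indices placed at one point. (If this map takes its values
    in $\F$, the point is no longer used.)
  \item The identity matrix of order $k$, with its indices placed at
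    two points $y$ and $y'$, satisfies $H=\|y-y'\|\log k$.
  \item If $T_1,\ldots,T_r$ have the same format and the same
    placement, on a set of points $S$, then
    \begin{align*}
      H(T_1+\ldots+T_r)\leq\max_iH(T_i)+\delta(S)\log r.
    \end{align*}
    Here $\delta(S)=\sqrt{2\pi}\,\E\max_{y\in S}\langle g,y\rangle$,
    for a standard Gaussian vector $g$.
  \end{enumerate}
\end{proposition}

We only need it through the next statement. The proof uses OpenAI's
construction with two centers (see~\cite[Lemma~5.2]{Raz26}), and we
claim no novelty for it.

\begin{proposition}\label{Prop_wires}
  Let $W$ be the tensor of a system of $M$ wires and let $K\geq1$.
  Assume that $W=T_1+\ldots+T_r$, where each $T_i$ has rank at most $s$
  across some set which cuts at least $K$ wires. If
  $s\leq n^{\sqrt K/2}$, then
  \begin{align*}
    K\log n\leq48M\sqrt{\log(2M)}\,\log r.
  \end{align*}
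\end{proposition}

\begin{proof}
  We work in $\R^M$. We place one end of the $i$-th wire at the $i$-th
  unit vector, and its other end at the opposite vector. Let $y_j$ be
  the point of the end $j$ and let $S$ be the set of these $2M$ points.
  By Properties~1 and~3, $H(W)=2M\log n$. The expected maximum of $2M$
  standard Gaussian variables is at most $\sqrt{2\ln(2M)}$, so
  $\delta(S)\leq3\sqrt{\log(2M)}$.

  Let $T$ be one of the summands, of rank at most $s$ across $A$. The
  vector $w=\sum_{j\in A}y_j$ has a coordinate $\pm1$ for each wire cut
  by $A$, and its other coordinates are zero. So $\|w\|\geq\sqrt K$.
  Put $\eta=\sqrt K/(4M)$ and $c=\eta w/\|w\|$. As $0<\eta<1$, the
  points $c$ and $0$ are distinct and do not belong to $S$.

  Consider the tensor product of the following identity matrices: one
  of order $s$ between $c$ and $0$, one of order $n$ between $c$ and
  $y_j$ for each $j\in A$, and one of order $n$ between $0$ and $y_j$
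  for each $j\notin A$. Write $T=\sum_{i=1}^sg_i\otimes h_i$, with
  $g_i$ on $A$ and $h_i$ on $J\setminus A$. We apply at $c$ the linear
  form $(i,\lambda_A)\mapsto g_i(\lambda_A)$, and at $0$ the linear
  form $(i,\lambda_{J\setminus A})\mapsto h_i(\lambda_{J\setminus A})$.
  The result is $T$. Since
  \begin{align*}
    \|y_j-c\|=\sqrt{1-2\langle y_j,c\rangle+\eta^2}
    \leq1-\langle y_j,c\rangle+\eta^2/2,
  \end{align*}
  Properties~1, 2 and~3 give
  \begin{align*}
    H(T)&\leq\left(2M-\eta\sqrt K+M\eta^2\right)\log n+\eta\log s\\
    &\leq\left(2M-\frac{\eta\sqrt K}2+M\eta^2\right)\log n
    =\left(2M-\frac K{16M}\right)\log n.
  \end{align*}
  By Property~4, we get $\frac K{16M}\log n\leq\delta(S)\log r$. \qed
\end{proof}

Next, we cut a circuit at a threshold, as in the parallelization
results of~\cite{Hya79,VSBR83,AV08,Tav15}. Here the degree only counts
some marked sets of variables.

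\begin{proposition}\label{Prop_cut}
  Let $Y_1,\ldots,Y_d$ be disjoint sets of variables, and suppose that
  at least $q\geq1$ elements of $[d]$ are marked. If a circuit computes
  a polynomial $C$, then
  \begin{align*}
    C_{[d]}=\sum_A\ \sum_{\alpha\textrm{ gate}}[\alpha]_A\,h_{\alpha,A},
  \end{align*}
  where $A$ ranges over the subsets of $[d]$ with at least $q$ and
  fewer than $2q$ marked elements, and $h_{\alpha,A}$ is
  set-multilinear on $[d]\setminus A$.
\end{proposition}

\begin{proof}
  We show by induction on the gate $\beta$ that, for every set $B$ with
  at least $q$ marked elements, $[\beta]_B$ has such an expression with
  $B$ in place of $[d]$. If $B$ has fewer than $2q$ marked elements, we
  take the single term $[\beta]_B\cdot1$. Assume now that it has at
  least $2q$.
  \begin{itemize}
  \item If $\beta$ is an input, then $[\beta]_B=0$ because $|B|\geq2$.
  \item If $\beta$ is a sum, we add the expressions of its children.
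  \item If $\beta$ is the product of $\beta'$ and $\beta''$, then
    $[\beta]_B=\sum_{B'\subseteq B}[\beta']_{B'}[\beta'']_{B\setminus B'}$.
    In each term, one of the sets $B'$ and $B\setminus B'$ has at least
    $q$ marked elements. We apply the induction hypothesis to that
    factor, and we multiply by the other one. \qed
  \end{itemize}
\end{proof}

The last proposition is the reason for our choice of rings. We say that
$\sigma\in\{0,1\}^{E^2}$ is \emph{half-way} if exactly $m^2/2$ cells
are in state $1$. A set of ports is \emph{$\sigma$-closed} if it is a
union of pairs given by the states $\sigma_t$. From now on, we set
\begin{align*}
  q=2^{-20}m\quad\textrm{and}\quad K=\frac q{2\Delta}=2^{-45}m.
\end{align*}

\begin{proposition}\label{Prop_half}
  Let $\sigma$ be half-way. We can mark at least $q$ ports, at most one
  in each cell, so that the following holds. Every $\sigma$-closed set
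  with at least $q$ and fewer than $2q$ marked ports cuts at least $K$
  wires.
\end{proposition}

The next section is devoted to its proof.

\section{Proof of Proposition~\ref{Prop_half}}

The proof has three steps. We find two adjacent edges on which $\sigma$
behaves differently. We deduce that the rings and the pairs of $\sigma$
contain a copy of a dense subgraph of the expander. Then we use the
expansion of this copy.

\paragraph{Two adjacent edges.}
We view $\sigma$ as a function of two independent uniform edges $e$ and
$f$. Its variance is $1/4$. By the Efron--Stein inequality,
\begin{align*}
  \frac14\leq\E_e\Var_f\sigma(e,f)+\E_f\Var_e\sigma(e,f).
\end{align*}
The definitions of the rings and of the states are invariant when we
exchange $e$ with $f$ and rows with columns. So we can assume that the
first term is at least $1/8$.

Choose a uniform vertex $v$, and then two independent uniform edges
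$f,f'$ containing $v$. Each of these edges is uniform in $E$. Let $B$
be the vertex-edge incidence matrix. The matrix $BB^\top$ is the
adjacency matrix plus $\Delta$ times the identity. Hence $B^\top B$ has
the eigenvalue $2\Delta$ on constant functions, and its other
eigenvalues are at most $\Delta+2\sqrt\Delta\leq3\Delta/2$. If
$\varphi:E\to\R$ has mean zero, then $\|\varphi\|^2=p\Delta\Var\varphi$
and
\begin{align*}
  \E\left[\varphi(f)\varphi(f')\right]=\frac{\|B\varphi\|^2}{2p\Delta^2}
  \leq\frac34\Var\varphi.
\end{align*}
It follows that $\E(\varphi(f)-\varphi(f'))^2\geq\frac12\Var\varphi$
for every $\varphi:E\to\R$. We apply this to $\varphi=\sigma(e,\cdot)$
and we average over $e$. We obtain a vertex $v$ and two edges
$f,f'\ni v$ such that
\begin{align*}
  \sigma(e,f)\neq\sigma(e,f')\quad\textrm{for at least $m/16$ edges $e$.}
\end{align*}

\paragraph{A dense subgraph.}
Let $e$ be one of these edges, with endpoints $e_L\in L$ and
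$e_R\in R$. The ring $\langle e,v\rangle$ has a port in the cell
$(e,f)$ and a port in the cell $(e,f')$. As the two states differ, one
of these ports is paired with the column port for $e_L$ and the other
with the column port for $e_R$. After exchanging $f$ and $f'$ if
needed, there are at least $m/32$ edges $e$ for which $e_L$ is used in
the cell $(e,f)$ and $e_R$ in the cell $(e,f')$.

In the subgraph formed by these edges, we delete vertices of degree
less than $\Delta/128$ for as long as possible. This removes at most
$2p\Delta/128=m/64$ edges. We are left with a subgraph $Z$ which has at
least $m/64\geq q$ edges and minimum degree at least $\Delta/128$.

We attach distinct rings to the edges and to the vertices of $Z$:
\begin{align*}
  \rho(e)=\langle e,v\rangle,\qquad
  \rho(u)=\langle u,f\rangle\ \textrm{ if }u\in L,\qquad
  \rho(u)=\langle u,f'\rangle\ \textrm{ if }u\in R.
\end{align*}
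By construction,
\begin{equation}\label{Eq_link}
  \begin{array}{c}
    \textrm{if $u$ is an endpoint of an edge $e$ of $Z$,}\\
    \textrm{then $\sigma$ pairs a port of $\rho(e)$ with a port of $\rho(u)$.}
  \end{array}
\end{equation}
For each edge $e$ of $Z$, we mark the port of $\rho(e)$ which lies in
the cell $(e,f)$. There are at least $q$ marked ports, and they are in
different cells.

\paragraph{Expansion.}
Let $A$ be a $\sigma$-closed set. Let $S$ be the set of edges of $Z$
whose marked port is in $A$, and assume that $q\leq|S|<2q$. We call a
ring \emph{split} if it has a port in $A$ and a port outside $A$. The
wires of a ring form a cycle, so $A$ cuts a wire in each split ring. It
is then enough to show that more than $K$ rings are split. Suppose that
at most $K$ are.

Let $U$ be the set of vertices $u$ of $Z$ such that
$\rho(u)\subseteq A$, and let $e(U)$ be the number of edges of the
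expander with both endpoints in $U$. Take $e\in S$. If none of the
rings $\rho(e)$, $\rho(e_L)$ and $\rho(e_R)$ is split, then
by~(\ref{Eq_link}) all three are contained in $A$. One split ring
concerns at most $\Delta$ edges. Therefore
\begin{align}\label{Eq_many}
  e(U)\geq q-\Delta K=q/2.
\end{align}

On the other hand, let $e$ be an edge of $Z$ with an endpoint in $U$.
By~(\ref{Eq_link}), the ring $\rho(e)$ meets $A$. So either $e\in S$ or
$\rho(e)$ is split. There are thus at most $2q+K\leq3q$ such edges.
Counting degrees in $Z$, we get $|U|\Delta/128\leq6q$, that is,
$|U|\leq768q/\Delta$. The expander mixing lemma now gives
\begin{align*}
  e(U)&\leq\frac\Delta p\,|U\cap L|\,|U\cap R|
  +2\sqrt\Delta\,\sqrt{|U\cap L|\,|U\cap R|}\\
  &\leq\frac{\Delta|U|^2}{4p}+\sqrt\Delta\,|U|
  \leq\frac{768^2q^2}{4m}+\frac{768q}{\sqrt\Delta}
  =\frac9{64}q+\frac{12}{64}q.
\end{align*}
This contradicts~(\ref{Eq_many}), and Proposition~\ref{Prop_half}
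follows. \qed

\section{Proof of Theorem~\ref{Thm_main}}

There is an obvious way to derive $P$. We go from $P_{\mathbf 0}$ to
$P_{\mathbf 1}$ by changing the state of one cell at a time. This path
meets a polynomial $P_\sigma$ with $\sigma$ half-way, and the
propositions above show that such a polynomial is hard.

A general derivation does not have to follow one path. It can use
different paths for different monomials, with cancellations between
them, and it can change many cells at once by multiplying placeholders.
So we do not try to extract one hard polynomial $P_\sigma$ from it.
Instead, we view the derivation as a flow of value $W$ from $\mathbf 0$
to $\mathbf 1$ in the cube of states, and we add up everything which
crosses the middle of the cube. All the pieces are tensors on the same
set of ends, so Proposition~\ref{Prop_wires} handles them together.

\begin{lemma}\label{Lem_main}
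  Assume that $P$ has an IPS derivation of size $s$ from the $2\times2$
  minors of the $X_t$. Then $W$ is a sum of at most $2^{4m^2}$ tensors,
  each of which has rank at most $s$ across some set which cuts at
  least $K$ wires.
\end{lemma}

We deduce the theorem before proving the lemma.

\begin{proof}[of Theorem~\ref{Thm_main}]
  Given a large $n$, let $m$ be the largest power of two such that
  $m^{7/2}\leq\log n$. Then $N=4m^2n^4=n^{4+o(1)}$, and $P$ has degree
  $2m^2\leq\log N$. A suitable expander can be found by exhaustive
  search in time $2^{O(m^2)}=N^{O(1)}$. So the first two points follow
  from Proposition~\ref{Prop_easy}.

  Suppose that $P$ has a derivation of size $s\leq n^{\sqrt K/2}$. We
  apply Lemma~\ref{Lem_main}, and then Proposition~\ref{Prop_wires}
  with $M=4m^2$ and $\log r\leq4m^2$. We obtain
  \begin{align*}
    2^{-45}m^{9/2}\leq K\log n\leq768\,m^4\sqrt{\log(8m^2)},
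  \end{align*}
  which is false when $m$ is large. Hence $s>n^{\sqrt K/2}$. Since
  $\sqrt K=\Omega(\sqrt m)=\Omega((\log n)^{1/7})$, this is the third
  point. \qed
\end{proof}

\begin{proof}[of Lemma~\ref{Lem_main}]
  Let $C(x,z)$ be the polynomial computed by the derivation.

  We grade the variables by vectors with one coordinate for each port.
  The variable $x_{ab}(\lambda)$ has degree one in the ports $a$ and
  $b$, and degree zero in the other ports. Every $2\times2$ minor is
  homogeneous for this grading, and we give to each placeholder the
  degree of its minor. Replacing the placeholders by the minors then
  preserves the grading. The polynomial $P$ has degree $(1,\ldots,1)$.
  So the terms of $C$ of degree $(1,\ldots,1)$ already give $P$ after
  this replacement.

  Let us describe the monomials of this degree. In a cell $t$, such a
  monomial covers each of the four ports exactly once. It does so
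  either with a product $\mu_t^0(\lambda)$, or with a product
  $\mu^1_t(\lambda)$, or with the placeholder of the minor
  $\mu^0_t(\lambda)-\mu^1_t(\lambda)$. We denote this placeholder by
  $\mu_t^*(\lambda)$. The monomials of degree $(1,\ldots,1)$ are thus
  the
  \begin{align*}
    \mu_\tau(\lambda)=\prod_{t\in E^2}\mu_t^{\tau_t}(\lambda),\qquad
    \tau\in\{0,1,*\}^{E^2},\ \lambda\in[n]^J,
  \end{align*}
  and these monomials are all distinct. Let $T_\tau(\lambda)$ be the
  coefficient of $\mu_\tau(\lambda)$ in $C$. As $C(x,0)=0$, we have
  $T_\tau=0$ whenever $\tau$ contains no star.

  A \emph{completion} of $\tau$ is an element $\sigma$ of
  $\{0,1\}^{E^2}$ which agrees with $\tau$ outside the stars. For a
  completion, we put $\varepsilon(\tau,\sigma)=(-1)^k$, where $k$ is
  the number of stars replaced by $1$. For any other $\sigma$, we put
  $\varepsilon(\tau,\sigma)=0$. When the placeholders are replaced by
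  the minors, $\mu_\tau(\lambda)$ becomes
  $\sum_\sigma\varepsilon(\tau,\sigma)\mu_\sigma(\lambda)$. Comparing
  with the coefficients of $P$, we find
  \begin{align*}
    \sum_\tau\varepsilon(\tau,\sigma)\,T_\tau=
    \begin{cases}
      W&\textrm{if }\sigma=\mathbf 0,\\
      -W&\textrm{if }\sigma=\mathbf 1,\\
      0&\textrm{otherwise.}
    \end{cases}
  \end{align*}
  Let $|\sigma|$ be the number of ones in $\sigma$. We add these
  equations over all $\sigma$ with $|\sigma|\leq m^2/2$:
  \begin{align}\label{Eq_flow}
    W=\sum_\tau c_\tau T_\tau,\qquad\textrm{where}\quad
    c_\tau=\sum_{|\sigma|\leq m^2/2}\varepsilon(\tau,\sigma).
  \end{align}

  Consider a $\tau$ such that $c_\tau T_\tau\neq0$. It contains a star,
  so the signs of all its completions add up to zero. Since
  $c_\tau\neq0$, it has a completion with $|\sigma|\leq m^2/2$ and
  another one with $|\sigma|>m^2/2$. By changing one star at a time, we
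  find a half-way completion $\sigma$. We mark the ports given by
  Proposition~\ref{Prop_half} for this $\sigma$.

  We now partition the ports into $d\leq2m^2$ blocks. A cell with
  $\tau_t\in\{0,1\}$ gives two blocks, which are the two pairs of its
  state. A cell with $\tau_t=*$ gives one block of four ports. Each
  block is $\sigma$-closed and contains at most one marked port. We
  mark the blocks which contain one.

  Let $Y_i$ be the set of those variables and placeholders whose degree
  is the indicator vector of the $i$-th block. The sets
  $Y_1,\ldots,Y_d$ are disjoint, the elements of $Y_i$ are in bijection
  with the labelings of the $i$-th block, and
  \begin{align*}
    C_{[d]}=\sum_\lambda T_\tau(\lambda)\,\mu_\tau(\lambda).
  \end{align*}
  By Proposition~\ref{Prop_cut}, we can write
  $T_\tau=\sum_AT_{\tau,A}$, where $A$ ranges over the unions of blocks
  with at least $q$ and fewer than $2q$ marked ports. The tensor
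  $T_{\tau,A}$ has one term for each gate, and this term has rank at
  most one across $A$. So $T_{\tau,A}$ has rank at most $s$ across $A$.
  Moreover $A$ is $\sigma$-closed, so it cuts at least $K$ wires by
  Proposition~\ref{Prop_half}.

  We substitute these decompositions in~(\ref{Eq_flow}). There are at
  most $3^{m^2}$ choices for $\tau$, and then at most $2^{2m^2}$
  choices for $A$. This makes at most $2^{4m^2}$ tensors. \qed
\end{proof}

\section{An upper bound}\label{Sec_upper}

Strassen~\cite{Str73} proved that divisions can be removed at
polynomial cost from circuits which compute polynomials of low degree.
Hrube\v{s} and Tzameret~\cite{HT15} proved the analogous statement for
equational proofs without hypotheses. As the ideal $I$ is prime, it is
sound to divide a member of $I$ by any of its factors which is not in
$I$, and one could hope to remove these divisions too. This is not
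possible, even for a single division by a monomial.

\begin{theorem}\label{Thm_upper}
  Let $\xi_t$ be any entry of $X_t$, and let $\xi=\prod_t\xi_t^2$. Then
  $\xi P$ has an IPS derivation of size $N^{O(1)}$ from the $2\times2$
  minors of the $X_t$.
\end{theorem}

\begin{proof}
  Let $V_t$ be the matrix obtained as the product of the column and the
  row of $X_t$ which contain $\xi_t$. Each entry of $\xi_tX_t-V_t$ is
  either zero or, up to sign, a $2\times2$ minor of $X_t$. Let $Z_t$ be
  this matrix with each minor replaced by its placeholder. We set
  \begin{align*}
    C(x,z)=P\big((V_t+Z_t)_t\big).
  \end{align*}
  By Proposition~\ref{Prop_easy}, this polynomial has a circuit of size
  $N^{O(1)}$. The matrices $V_t$ have rank one and $P\in I$, so
  $C(x,0)=0$. When we replace the placeholders by the minors, we get
  $P((\xi_tX_t)_t)$. This equals $\xi P$, because $P$ is homogeneous of
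  degree two in each matrix $X_t$. \qed
\end{proof}

\begin{corollary}
  Over every field, there are a prime ideal generated by quadratic
  binomials, a monomial $\xi$ outside this ideal and a polynomial $P$,
  both of degree at most $\log N$, such that $\xi P$ has a derivation
  of size $N^{O(1)}$ whereas every derivation of $P$ has size
  $N^{\Omega((\log N)^{1/7})}$.
\end{corollary}

Theorem~\ref{Thm_upper} also shows where our method stops. The proof of
Lemma~\ref{Lem_main} uses that each port has degree exactly one, and
two more variables in each cell are enough to make the derivation
short. A refutation of the minors together with $1-P$ has much more
room than this, since a derivation of any power of $P$ yields one.

\begin{question}
  Is there an explicit unsatisfiable system of polynomially many
  equations of constant degree whose IPS refutations all have
  superpolynomial size?
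\end{question}

\end{document}
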